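\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Trd}{\operatorname{Trd}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\st}[1]{{}^*{#1}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}

\begin{document}

\title[Commutator width]{Cocompact lattices of finite commutator width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a central division algebra of degree $n \geqslant 11$ over $\Q$ which splits over $\R$ and which, at each prime, either splits or remains a division algebra. (The local conditions are automatic if $n$ is prime.) We prove, unconditionally, that the congruence subgroups of $\SL_1(D)$ have finite commutator width. These groups are cocompact lattices in $\SL_n(\R)$. The proof combines generic tori with a circle method over $D$.
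\end{abstract}

\maketitle

\section{Introduction}

Prasad and Rapinchuk showed in \cite{PR-open} that the generic elements of a finitely generated Zariski-dense subgroup form an open set. The reason is that the position of a maximal torus at a given prime is an open condition, and that finitely many such conditions force the torus to be generic. Here we use tori obtained in this way, together with the circle method, to answer a question on another subject: can a cocompact lattice in a noncompact simple Lie group have finite commutator width? We first fix the terminology.

\smallskip

A group $\Lambda$ has \emph{finite commutator width} if there is an integer $g$ such that every element of $[\Lambda , \Lambda]$ is a product of $g$ commutators. For the fundamental group of a manifold, this says that every null-homologous loop bounds a singular surface of genus $g$.

Let $D$ be a central division algebra of degree $n$ over $\Q$ with the following property:

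\smallskip

\noindent $(*)$ \ $D \otimes \R \simeq M_n(\R)$, and for each prime $\ell$ the algebra $D_\ell = D \otimes \Q_\ell$ is either $M_n(\Q_\ell)$ or a division algebra.

\smallskip

\noindent Every $D$ of odd prime degree satisfies $(*)$. So does, for any $n$, the algebra with invariants $1/n$ and $-1/n$ at two given primes and $0$ elsewhere. Let $G = \SL_{1 , D}$, let $\cO$ be a maximal order of $D$, and set
$$
\Gamma(m) = \{ \gamma \in \cO \ \vert \ \Nrd \gamma = 1, \ \gamma \equiv 1 \ (\mathrm{mod}\: m\cO) \}.
$$
This is a cocompact lattice in $G(\R) = \SL_n(\R)$, and it is torsion-free for $m \geqslant 3$. Our main result is the following.

\medskip

\noindent {\bf Theorem 1.} {\it Assume that $D$ satisfies $(*)$ and that $n \geqslant 11$. Then every group that contains some $\Gamma(m)$ as a subgroup of finite index has finite commutator width.}

\medskip

Algebras ramified at different sets of primes give incommensurable lattices, so we obtain:

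\medskip

\noindent {\bf Corollary.} {\it For every $n \geqslant 11$, the group $\SL_n(\R)$ contains infinitely many pairwise incommensurable torsion-free cocompact lattices of finite commutator width.}

\medskip

Cocompact lattices of rank one have infinite commutator width, because they carry many quasimorphisms \cite{EF}. In higher rank this obstruction vanishes by the theorem of Burger and Monod \cite{BM}, and finite width is expected. It is known for many non-cocompact lattices, where it comes from bounded generation by unipotent elements; see Carter--Keller \cite{CK}, Tavgen \cite{Tav} and, for general words in $\SL_n(\Z)$, Avni--Meiri \cite{AM1}. Cocompact lattices have no nontrivial unipotent elements, and they are not boundedly generated \cite{CRRZ}. The work closest to ours is that of Avni and Meiri \cite{AM2}. Assuming the Generalized Riemann Hypothesis, they prove that many conjugacy classes have finite width in certain anisotropic $S$-arithmetic groups of orthogonal type. Orthogonal groups have a large supply of semi-simple subgroups, whereas for prime $n$ the proper connected $\Q$-subgroups of our $G$ are tori. As far as we know, Theorem 1 gives the first unconditional examples of cocompact lattices of finite commutator width in a noncompact simple Lie group, and no cocompact examples in $\SL_n(\R)$ were known even conditionally. We do not treat all higher rank lattices, and the proof gives no numerical bound for the width.

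\smallskip

The first step is to show that, near the identity, conjugation by an element of $D^\times$ changes an element of $\Gamma(m)$ by a bounded number of commutators.

\medskip

\noindent {\bf Theorem 2.} {\it Let $D$ be as in Theorem 1. There is an integer $p$, depending only on $n$, with the following property. For every $m$ and every $t \in D^\times$ there is a multiple $m'$ of $m$ such that, for all $\gamma \in \Gamma(m')$, the element $t\gamma t^{-1}\gamma^{-1}$ is a product of $2p$ commutators of elements of $\Gamma(m)$.}

\medskip

This rests on the remark that $c$ commutes with $1 - c$. Thus, if $1 - c = xd$ with $c, x \in \Gamma(m)$, then $dcd^{-1} = x^{-1}cx$. We produce such $c$ by the circle method in \S\S\ref{S:Sums}--\ref{S:Two}. The bilinear treatment of sums over a group is modelled on the work of Bourgain and Kontorovich \cite{BK}. A different circle method over quaternion algebras is developed in \cite{NCM}, where the use of noncommutative Dirichlet arcs is suggested.

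In \S\ref{S:One} we pass to an ultrapower, where Theorem 2 yields a central extension of an adelic group. Its commutators are controlled by pairs of commuting rational elements, which are constructed in \S\ref{S:Tori} by the method of \cite{PR-generic}, \cite{PR-open}. The use of nonstandard models for such questions is due to Carter, Keller and Paige (see \cite{Morris}), and the idea of a nonstandard metaplectic kernel is due to Avni and Meiri \cite{AM2}. The classical models for \S\ref{S:One} are \cite{BMS} and \cite{PR-met}.

\medskip

\noindent {\bf Notation.} From now on $D$ is as in Theorem 1, $\ell$ is a prime, and $\cA$ is the nonempty set of primes where $D$ ramifies. For $\ell \notin \cA$ we identify $\cO_\ell$ with $M_n(\Z_\ell)$. We write $D_\A = M_n(\R) \times D_f$ for the adeles of $D$, and $\widehat{\cO} = \prod \cO_\ell$. Characteristic polynomials are always the reduced ones. The Hasse--Schilling theorem gives $\Nrd D^\times = \Q^\times$, and then strong approximation for $G$ gives $D_f^\times = \widehat{\cO}^\times D^\times$ (see \cite{PlR} for both theorems).

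In Theorems 1 and 2 we may replace $m$ by a multiple. So we assume that the set $\Sigma$ of prime divisors of $m$ contains $\cA$, and put $\Gamma = \Gamma(m)$. The closure of $\Gamma$ in $G(\A_f)$ is the principal congruence subgroup $U = \prod U_\ell$ of level $m$. By Gaussian elimination, all elements of the groups $\SL_n(\Z_\ell)$ are products of a fixed number of commutators. For $\ell \in \Sigma$, the products of a fixed number of commutators of $U_\ell$ cover an open subgroup, since the Lie algebra is perfect. Hence $U$ has finite commutator width, and $U' = [U , U] = \prod U'_\ell$ is open. Both $U$ and $U'$ are normalized by $\widehat{\cO}^\times$, and by $D_\ell^\times$ for $\ell \in \cA$.

\section{Commuting elements with prescribed local behavior}\label{S:Tori}

\begin{prop}\label{P:pairs}
Let $S \supset \cA$ be a finite set of primes. For $\ell \in S$, let $T_\ell$ be a maximal $\Q_\ell$-torus of $G$ and let $g_\ell , h_\ell \in T_\ell(\Q_\ell)$. Then there are commuting elements $\gamma , \delta \in G(\Q)$, arbitrarily close to $g_\ell$ and $h_\ell$ for all $\ell \in S$, such that for each $\ell \notin S$ at least one of $\gamma , \delta$ lies in $\SL_n(\Z_\ell)$.
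\end{prop}
\begin{proof}
To the conjugacy classes of the symmetric group $S_n$ assign distinct auxiliary primes $\ell \notin S$. At each of them choose an unramified maximal torus $T_\ell$ whose Frobenius lies in the corresponding class. The map
$$
G(\Q_\ell) \times (T_\ell)_{\mathrm{reg}}(\Q_\ell) \to G(\Q_\ell), \ \ \ (u , t) \mapsto utu^{-1},
$$
is open \cite[Lemma 3.1]{PR-open}. By weak approximation for $G$, there is therefore a regular semi-simple $x \in G(\Q)$ whose centralizer $T$ equals $u_\ell T_\ell u_\ell^{-1}$, with $u_\ell$ as close to $1$ as we wish, at the primes of $S$ and at the auxiliary primes. The Galois group of the characteristic polynomial of $x$ meets every conjugacy class of $S_n$, so it is $S_n$ by Jordan's theorem. In other words, $T$ is generic.

The norm one torus of an extension of degree $n$ with Galois group $S_n$ has weak approximation (Voskresenskii--Kunyavskii, see \cite{Vos}). Choose $\gamma \in T(\Q)$ close to $u_\ell g_\ell u_\ell^{-1}$ for $\ell \in S$. Then choose $\delta \in T(\Q)$ close to $u_\ell h_\ell u_\ell^{-1}$ for $\ell \in S$, and close to $1$ at the finitely many other primes where $\gamma$ is not integral.
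\end{proof}

We need two more constructions of this kind, in which norms are prescribed exactly. For them it is convenient to express openness in terms of polynomials.

\begin{lemma}\label{L:poly}
{\rm (1)} Let $x \in D_\ell$ have a separable characteristic polynomial. Then the characteristic polynomials of the elements of any neighborhood of $x$ include all monic polynomials of degree $n$ that are sufficiently close to that of $x$.

{\rm (2)} Let $f \in \Q[X]$ be separable, and suppose that for each $\ell \in \cA$ it is the characteristic polynomial of an element of $D_\ell$. Then $f$ is the characteristic polynomial of some $y \in D$. For any $\ell$, all elements of $D_\ell$ with characteristic polynomial $f$ are $D_\ell^\times$-conjugate to $y$.
\end{lemma}
\begin{proof}
(1) On the algebra $\Q_\ell[x]$, the Jacobian at $x$ of the characteristic polynomial map is a nonzero Vandermonde determinant.

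(2) For $\ell \in \cA$ the algebra $D_\ell$ is a division algebra, so $f$ is irreducible over $\Q_\ell$. Hence $\Q[X]/(f)$ is a field of degree $n$ that splits $D$ at every place, and so it embeds in $D$. The last assertion is the Skolem--Noether theorem for $\ell \in \cA$, and linear algebra otherwise.
\end{proof}

\begin{lemma}\label{L:units}
There are a power $m_1$ of $m$ and a monic $f_0 \in \Z[X]$ of degree $n$ with $f_0(0) = (-1)^n$ such that every monic $f \in \Z[X]$ of degree $n$ with $f(0) = (-1)^n$ and $f \equiv f_0 \ (\mathrm{mod}\: m_1)$ is the characteristic polynomial of an element of $\Gamma \cap U'$.
\end{lemma}
\begin{proof}
For each $\ell \in \Sigma$ pick an element of $U'_\ell$ with separable characteristic polynomial, and let $f_0$ approximate these polynomials. By Lemma \ref{L:poly}(1), if $m_1$ is large then every $f$ as in the statement is separable and is the characteristic polynomial of an element of $U'_\ell$, for each $\ell \in \Sigma$. For $\ell \notin \Sigma$ the companion matrix shows the same. So the element $y$ of Lemma \ref{L:poly}(2) is conjugate into $U'$ under $D_f^\times = \widehat{\cO}^\times D^\times$. Since $\widehat{\cO}^\times$ normalizes $U'$, it is conjugate into $U'$ under $D^\times$.
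\end{proof}

A subscript $\cA$ or $\Sigma$ will indicate the product over that set of primes.

\begin{lemma}\label{L:ramified}
Let $h \in D_\cA^\times$ and $z \in \Q_\cA^\times$ be such that $\Nrd h$ and $z^n$ lie in $\Q^\times$. Then there are $\lambda \in \Q^\times$ and commuting elements $x , y \in D^\times$ with $x \in \lambda z U'_\cA$ and $y \in hU'_\cA$.
\end{lemma}
\begin{proof}
Moving $h$ within $hU'_\cA$, we may assume that each $h_\ell$ has a separable characteristic polynomial and nonzero trace. Then $f_\ell(X) = \Nrd(1 - Xh_\ell)$ has $f_\ell(0) = 1$ and $f'_\ell(0) \neq 0$. Choose $\lambda$ so that $\lambda z$ is very close to $1$ and $u = (\lambda z)^n \neq 1$. There are small nonzero $b_\ell \in \Q_\ell$ with $f_\ell(b_\ell) = u$. The element $1 - b_\ell h_\ell$ is close to $1$ and has norm $u$, so it lies in $\lambda z_\ell U'_\ell$.

Approximate the $b_\ell$ by $b \in \Q$, and the $f_\ell$ by $f \in \Q[X]$ with the same constant and leading coefficients and with $f(b) = u$. This is possible because the last condition can be solved for the coefficient of $X$. By Lemma \ref{L:poly} and the density of $D^\times$ in $D_\cA^\times$, there is $y \in D$ close to $h$ with $\Nrd(1 - Xy) = f(X)$. Then $y$ and $x = 1 - by$ have exactly the required norms, and so they lie in the required cosets.
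\end{proof}

\section{An estimate for exponential sums}\label{S:Sums}

Fix a nontrivial character $\psi$ of $\A/\Q$ and put $e(x) = \psi(\Trd x)$ for $x \in D_\A$. The lattice $D$ is its own annihilator for the symmetric pairing $e(xy)$, and we give it covolume $1$. For $g \in D_\A^\times$ let $\vert g \vert$ be the idelic norm of $\Nrd g$. Multiplication by $g$ scales volumes by $\vert g \vert^n$, and $\vert x \vert = 1$ for $x \in D^\times$. Elements of $D$ are embedded in $D_\A$ diagonally, whereas a real matrix used as a multiplier acts on the real component only. Let $\tau$ be the real scalar $2$ and let $Q = \vert \tau \vert = 2^n$. Implied constants may depend on all fixed data and on $\varepsilon > 0$. The letter $C$ denotes exponents that depend only on $n$.

The \emph{height} of $\xi \in D_\A$ is
$$
H(\xi) = H_\infty(\xi) \prod_\ell \, [\cO_\ell + \xi_\ell\cO_\ell : \cO_\ell]^{1/n}, \ \ \text{where} \ \ H_\infty(\xi) = \det(1 + \xi_\infty\xi_\infty^{\mathsf{T}})^{1/2}.
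$$
At a split prime the local factor is the largest absolute value of a minor, the empty minor included. The same holds up to constants at the real place. At a ramified prime the factor is $\max(1 , \vert \Nrd \xi_\ell \vert_\ell)$. Consequently
\begin{equation}\label{E:height}
H(\xi + x), \ H(x\xi), \ H(\xi x) \ll H(\xi) \ \ \text{for} \ x \ \text{in a compact set}.
\end{equation}
The shell $B_Y = \{ Y \leqslant H < 2Y \}$ is relatively compact and has volume $O(Y^C)$, since the real component and the denominator of its points are bounded by powers of $Y$.

\smallskip

Next we define weights on $\Gamma$. Normalize the Haar measure of $G(\R)$ so that $\Gamma$ has covolume $1$. Put
$$
\alpha = \diag(2, \ldots , 2, 2^{1-n}), \ \ \ \beta = \alpha/2, \ \ \ P = \diag(1, \ldots , 1, 0).
$$
Let $\varphi = \varphi_0$ be any continuous compactly supported probability density on $G(\R)$. For $j \geqslant 1$ fix such a density $\varphi_j \ll j^C$ supported within distance $\epsilon_0 j^{-2}$ of $1$, where $\epsilon_0$ is a small constant. With $\delta_\alpha$ the point mass at $\alpha$, set
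$$
w_j = \varphi_{j-1} * \delta_\alpha * \varphi_j, \ \ \ W_{i , j} = w_{i+1} * \cdots * w_j, \ \ \ W_k = W_{0 , k} * \varphi.
$$
For a function $f$ on $\Gamma$, define
$$
F_k^f(\xi) = \sum_{\gamma \in \Gamma} f(\gamma)W_k(\gamma)\, e(\xi\tau^{-k}\gamma), \ \ \ \ \Vert f \Vert_k^2 = \sum_{\gamma \in \Gamma} \vert f(\gamma) \vert^2 W_k(\gamma),
$$
and write $F_k$ when $f = 1$. These sums are periodic under $\tau^kD$.

\begin{prop}\label{P:sums}
Let $k$ be even and $1 \leqslant Y \ll Q^{k/2}$. Then:

\smallskip

{\rm (1)} $\vert F_k(\xi) \vert \ll Y^{(3-n)/2 + \varepsilon}$ for $\xi \in B_Y$;

\smallskip

{\rm (2)} if a measurable set $B \subset B_Y$ maps injectively to $D_\A/\tau^kD$, then for all $f$,
$$
\int_B \vert F_k^f(\xi) \vert^2 \, d\xi \ll Y^{4 - 1/n + \varepsilon} \, \Vert f \Vert_k^2.
$$
\end{prop}

We prepare the proof with four lemmas. In them, $\Omega$ is an arbitrary compact subset of $D_\A$, and $\Omega'$ denotes compact sets that depend only on $\Omega$.

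\begin{lemma}\label{L:geom}
{\rm (1)} For $g \in D_\A^\times$ we have $\#(D \cap g\Omega) \ll 1 + \vert g \vert^n$.

{\rm (2)} For $\xi \in D_\A$ there are $q(\xi) , q'(\xi) \in D_\A^\times$ with $\vert q(\xi) \vert = \vert q'(\xi) \vert \asymp H(\xi)^{-1}$ such that $q(\xi)$, $q'(\xi)$, $\xi q(\xi)$ and $q'(\xi)\xi$ lie in a fixed compact set, and
$$
\{ x \in \Omega \ \vert \ \xi x \in \Omega \} \subset q(\xi)\Omega'.
$$

{\rm (3)} If $\xi - \eta \in D_\A^\times$, then $\vert \xi - \eta \vert \ll H(\xi)H(\eta)$.

{\rm (4)} For large $i$, every coset of $\tau^{2i}D$ contains a point of height $O(Q^i)$.
\end{lemma}
\begin{proof}
(1) Since $D$ is a division algebra, the group $\{ \vert g \vert = 1 \}$ is compact modulo $D^\times$ \cite[Ch.\,IV, \S3]{Weil}. So we may assume that $g$ is a real scalar $\lambda > 0$. We are then counting the points of a fixed lattice in a ball of radius $O(\lambda)$ in $\R^{n^2}$.

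(2) At each place write $\xi = \kappa\delta\kappa'$, with $\delta$ diagonal and $\kappa , \kappa'$ orthogonal or in $\cO_\ell^\times$. (At a ramified prime these are $1 \times 1$ matrices over $D_\ell$.) Form $\delta^-$ by inverting the diagonal entries of absolute value $> 1$ and replacing the other diagonal entries by $1$. Take $q(\xi) = \kappa'^{-1}\delta^-$ and $q'(\xi) = \delta^-\kappa^{-1}$. The inclusion holds because each row of $q(\xi)^{-1}x$ is a row of $\kappa'x$ or of $\kappa^{-1}\xi x$.

(3) The element $q'(\xi)(\xi - \eta)q(\eta)$ lies in a fixed compact set.

(4) Let $\xi \in D_\A$, and let $\Omega_0$ be a compact neighborhood of $0$. If $\Omega$ is large, the volumes of the sets $\tau^{-i}\xi x + \Omega_0$, for $x \in D \cap \tau^i\Omega$, add up to more than the covolume $Q^{in}$ of $\tau^iD$. Hence there is a nonzero pair $(x , r) \in D^2$ with $\tau^{-i}x$ and $\tau^{-i}\xi x - \tau^ir$ bounded. For large $i$ we have $x \neq 0$, since otherwise $\vert \tau^ir \vert = Q^i$ would be bounded. Put $\eta = \xi - \tau^{2i}rx^{-1}$. Then $\tau^{-i}x$ and $\eta\tau^{-i}x$ are bounded, so (2) gives $Q^{-i} = \vert \tau^{-i}x \vert \ll H(\eta)^{-1}$.
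\end{proof}

The next lemma is a form of the large sieve.

\begin{lemma}\label{L:sieve}
There is a compact neighborhood $\Omega_0$ of $0$, depending only on $\Omega$, with the following property. Let $L \subset D_\A$ be a lattice whose annihilator $L^\perp$ has covolume $V$, and let $S(\xi) = \sum_{x \in L \cap \Omega} c_x e(\xi x)$. Then for any positive measure $\mu$,
$$
\int \vert S \vert^2 d\mu \ll V \sum_x \vert c_x \vert^2 \cdot \sup_\xi \sum_{\lambda \in L^\perp} \mu(\xi + \lambda + \Omega_0),
$$
with a constant that depends only on $\Omega$.
\end{lemma}
\begin{proof}
Take $\Omega_0$ symmetric and such that $\mathrm{Re}\: e(\xi x) \geqslant 1/2$ on $\Omega_0 \times \Omega$. Let $\rho$ be the uniform probability density on $\Omega_0$. Then $S = S' * \rho$, where the coefficients of $S'$ are at most $2\vert c_x \vert$ in absolute value. So $\int \vert S \vert^2 d\mu \leqslant \int \vert S' \vert^2 (\mu * \rho)$. Fold the last integral to $D_\A/L^\perp$ and apply Parseval's identity.
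\end{proof}

\begin{lemma}\label{L:weights}
{\rm (1)} If $u_1, \ldots , u_l \in G(\R)$ and $\sum \Vert u_j - 1 \Vert \leqslant 10\epsilon_0$, then $\alpha u_1 \cdots \alpha u_l = c\alpha^lc'$ with $c , c'$ in a fixed compact subset of $G(\R)$.

{\rm (2)} The function $W_{i , j}$ is supported on matrices of norm $O(2^{j-i})$. It satisfies $W_{i , j} \ll j^C Q^{-(j-i)(n-1)}$, and $\sum_{\gamma \in \Gamma} W_{i , j}(y\gamma y') \ll j^C$ for $y , y'$ in a compact set.
\end{lemma}
\begin{proof}
(1) As $\beta$ has operator norm $1$, the matrix $\beta u_1 \cdots \beta u_l$ is within $O(\epsilon_0)$ of $\beta^l$. Its upper left block $y_0$ of size $n - 1$ is thus close to $1$. Multiplying on both sides by bounded unipotent matrices, we bring the matrix to the form $\diag(y_0 , s)$. Comparing determinants gives $s = 2^{-nl}/\det y_0$, as required.

(2) By (1), $W_{i , j}$ is an average of functions $\varphi_i * \delta_g * \varphi_j$ with $g = c\alpha^lc'$ and $l = j - i$. This gives the support. Such a function is at most $O(j^C)$ times the volume of $\mathscr{C} \cap \alpha^l\mathscr{C}\alpha^{-l}$, for a fixed compact set $\mathscr{C}$. On that intersection $n - 1$ off-diagonal entries are $O(2^{-nl})$, so the volume is $O(Q^{-l(n-1)})$. The last bound holds because any right translate of a fixed compact set contains $O(1)$ points of $\Gamma$.
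\end{proof}

For $g \in G(\R)$ and $i \geqslant 1$, consider the shorter sums
$$
S_g^f(\eta) = \sum_{\gamma \in \Gamma} f(\gamma)W_{0 , 2i}(\gamma g^{-1})\, e(\eta\tau^{-2i}\gamma g^{-1}),
$$
again with $f$ omitted if $f = 1$. The points $\tau^{-2i}\gamma g^{-1}$ that occur lie in a fixed compact subset of $D_\A$.

\begin{lemma}\label{L:Weyl}
If $H(\eta) \ll Q^i$, then $\vert S_g(\eta) \vert^2 \ll i^C Q^{2i}H(\eta)^{-n}$, uniformly in $g$.
\end{lemma}
\begin{proof}
Since $\Gamma$ is cocompact in $G(\R) \times U$, we have $\Gamma g^{-1} = \Gamma y$ with $y$ in a fixed compact subset of this group. Put $\zeta = y\eta$, so that $H(\zeta) \asymp H(\eta)$. Unfold the convolution $W_{0 , 2i} = W_{0 , i} * W_{i , 2i}$. This presents $S_g(\eta)$ as the average, over $y'$ in a bounded fundamental domain for $\Gamma$ in $G(\R)$, of the sums
$$
\sum_{\gamma_1 , \gamma_2 \in \Gamma} a(\gamma_1)b(\gamma_2)\, e(\tau^{-2i}\zeta\gamma_1\gamma_2),
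$$
where $a(\gamma) = W_{0 , i}(\gamma y')$ and $b(\gamma) = W_{i , 2i}(y'^{-1}\gamma y_\infty)$. By Lemma \ref{L:weights}, both $\sum a(\gamma)^2$ and $\sum b(\gamma)^2$ are $O(i^CQ^{-i(n-1)})$.

Apply the Cauchy--Schwarz inequality in $\gamma_1$. Then apply Lemma \ref{L:sieve} with $L = \tau^{-i}D$ and with $\mu$ the sum of the point masses at the points $\tau^{-i}\zeta\gamma_1$, where $a(\gamma_1) \neq 0$. After taking differences, the square of the absolute value of our sum is seen to be $O(i^CQ^{-2i(n-1)}Q^{in}N)$, where
$$
N = \#\{ (x , r) \in D^2 \ \vert \ \tau^{-i}x \in \Omega, \ \tau^{-i}\zeta x - \tau^ir \in \Omega \}
$$
for a fixed $\Omega$. For such a pair, $q'(\zeta)\tau^ir$ is bounded. As $H(\zeta) \ll Q^i$, Lemma \ref{L:geom}(1) leaves $O(1)$ values of $r$. For a given $r$, the differences of the possible $x$ lie in $\tau^iq(\zeta)\Omega'$. Hence $N \ll (Q^i/H(\zeta))^n$, and the lemma follows.
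\end{proof}

{\it Proof of Proposition \ref{P:sums}.} Let $i$ be the least integer with $Q^i \geqslant c_0Y$, where $c_0$ is a large constant. Suppose first that $2i \geqslant k$, so that $Y \asymp Q^{k/2}$. Then $F_k(\xi)$ is an average of sums $S_g(g\xi)$, formed with $k/2$ in place of $i$ and with $g$ bounded, and (1) follows from Lemma \ref{L:Weyl}. By Parseval's identity and Lemma \ref{L:weights}, the integral in (2) is $O(k^CQ^k\Vert f \Vert_k^2)$, which is enough.

Now let $l = k - 2i > 0$. Let $g$ be a random element with density $W_{2i , k} * \varphi$, and put $z = \tau^{-l}g$. Then
\begin{equation}\label{E:average}
F_k^f(\xi) = \Ex\, S_g^f(z\xi).
\end{equation}
By Lemma \ref{L:weights}(1), $z = c_1\beta^lc_2$ with $c_1 , c_2$ in a fixed compact subset of $G(\R)$. Because of the last factor $\varphi$, we can take $c_2$ to have a bounded density. For $\xi \in B_Y$ set
$$
\eta = c_2\xi, \ \ \ \ \omega = H(\eta)/H(P\eta).
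$$
Since $P\eta = Pc_1^{-1}z\xi$, it follows from (\ref{E:height}) that
\begin{equation}\label{E:z}
Y/\omega \ll H(z\xi) \ll Y.
\end{equation}
By Cramer's rule, $\omega^{-2}$ is the last diagonal entry of $(1 + \eta_\infty\eta_\infty^{\mathsf{T}})^{-1}$. Thus $\omega \asymp \Vert Mv \Vert^{-1}$, where $M = (1 + \xi_\infty\xi_\infty^{\mathsf{T}})^{-1/2}$ and $v$ is the last column of $c_2^{-1}$. The vector $v$ has a bounded density supported in a fixed annulus, and the mean of $\Vert Mv \Vert^{-n}$ over the unit sphere is $1/\det M$. Therefore
\begin{equation}\label{E:moment}
\Ex\, \omega^n \ll Y.
\end{equation}
Now (\ref{E:average}), (\ref{E:z}), (\ref{E:moment}) and Lemma \ref{L:Weyl} give
$$
\vert F_k(\xi) \vert \ll Y^{1 - n/2 + \varepsilon}\, \Ex\, \omega^{n/2} \ll Y^{(3-n)/2 + \varepsilon},
$$
which is (1). For (2), the Cauchy--Schwarz inequality and (\ref{E:moment}) give
\begin{equation}\label{E:CS}
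\vert F_k^f(\xi) \vert^2 \ll Y^{1 - 1/n}\, \Ex \left( \omega^{1-n} \vert S_g^f(z\xi) \vert^2 \right).
\end{equation}
Fix $g$, $c_1$ and $c_2$, and let $\mu$ be the image under $\xi \mapsto z\xi$ of the measure $\omega^{1-n}d\xi$ on $B_Y$. We apply Lemma \ref{L:sieve} with $L = \tau^{-2i}Dg^{-1}$, so that $L^\perp = \tau^{2i}gD$.

\medskip

\noindent {\bf Claim.} {\it The supremum in Lemma \ref{L:sieve} is $O(Y)$.}

\medskip

By (\ref{E:z}), only points $\xi + \lambda$ of height $O(Y)$ contribute. Nonzero elements of $L^\perp$ have norm $Q^{2i} \geqslant c_0^2Y^2$, so for large $c_0$ Lemma \ref{L:geom}(3) allows at most one such point. It remains to bound the $\mu$-measure of a single translate of $\Omega_0$. If $z\xi$ lies in it, then the finite part of $\eta$ and the first $n - 1$ rows $\eta'$ of $\eta_\infty$ lie in a translate of a fixed compact set. Fix these, and let $y$ be the last row. Then $\omega \asymp \omega_0 := Y/H(P\eta)$, a quantity independent of $y$, while
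$$
\omega^2 = 1 + y(1 + \eta'^{\mathsf{T}}\eta')^{-1}y^{\mathsf{T}}.
$$
So $y$ ranges over a set of volume $O(\omega_0^nH_\infty(P\eta)) = O(\omega_0^{n-1}Y)$. This proves the claim.

\medskip

Using the bound for $W_{0 , 2i}$ in Lemma \ref{L:weights}, we conclude that
$$
\int \vert S_g^f \vert^2 d\mu \ll i^CQ^{2i}\, Y \sum_{\gamma} \vert f(\gamma) \vert^2 W_{0 , 2i}(\gamma g^{-1}).
$$
The expectation of the last sum is $\Vert f \Vert_k^2$. Integrating (\ref{E:CS}) now gives (2). \hfill $\Box$

\section{Proof of Theorem 2}\label{S:Two}

Call $d \in D^\times$ \emph{admissible} if for every $\ell$ there is $z \in U_\ell$ such that $1 - zd$ is a noncentral element of $U_\ell$. Put
$$
Z(d) = \{ c \in \Gamma \ \vert \ 1 - c \in \Gamma d \}.
$$

\begin{prop}\label{P:paths}
There is an integer $p$, depending only on $n$, such that for every admissible $d$ the products of $p$ elements of $Z(d) \cup Z(d)^{-1}$ cover a congruence subgroup of $\Gamma$.
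\end{prop}
\begin{proof}
An even $p \geqslant 4$ will be chosen below. For $\gamma \in \Gamma$ consider the linear forms
$$
L_1 = x_1 - x_2\gamma, \ \ L_2 = x_3 - x_2, \ \ L_3 = x_3 - x_4, \ \ \ldots , \ \ L_p = x_1 - x_p.
$$
It suffices to find $x_1, \ldots , x_p \in \Gamma$ with all $L_j \in \Gamma d$, whenever $\gamma$ is close enough to $1$ in $U$. Indeed, $x - y \in \Gamma d$ implies $x^{-1}y \in Z(d)$, and
$$
\gamma = (x_2^{-1}x_3)(x_3^{-1}x_4) \cdots (x_p^{-1}x_1)(x_1^{-1}x_2\gamma).
$$

{\it The limit measure.} Let $\nu_k$ be the measure on $D_\A$ with mass $W_k(x)$ at $\tau^{-k}x$, for $x \in \Gamma$. Let $\mathscr{V}$ be the manifold of real matrices of rank $n - 1$, on which $G(\R) \times G(\R)$ acts transitively. By definition, $W_k$ is the density of a product $ug_ku'$ of independent random elements, where $u$ and $u'$ have density $\varphi$ and the law of $g_k$ does not depend on $\varphi$. By Lemma \ref{L:weights}(1), along a subsequence of even $k$ the law of $2^{-k}g_k$ converges to that of a random element $v$ of a compact subset of $\mathscr{V}$. We keep $k$ in this subsequence. Let $\nu_\infty$ be the law of $uvu'$, and let $\nu_f$ be the Haar probability measure of $U$.

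Then $\nu_k \to \nu := \nu_\infty \otimes \nu_f$ weakly. This is the usual deduction of equidistribution from mixing (cf.\,\cite{EM}). For a coset $\gamma_0\Gamma'$ of a normal subgroup of finite index and for $\Phi \in C_c(G(\R)^2)$, we have
$$
\sum_{x \in \gamma_0\Gamma'} \int \Phi(u , g^{-1}u^{-1}x)\, du \longrightarrow \frac{1}{[\Gamma : \Gamma']} \int \Phi \ \ \ \text{as} \ g \to \infty.
$$
For $\Phi = \Phi_1 \otimes \Phi_2$ this is the Howe--Moore theorem \cite{HM}. By approximation it holds for all $\Phi$, uniformly on bounded equicontinuous families with a common compact support. Apply it to $\varphi(u)\varphi(u')\Psi(2^{-k}ug_ku')$, for a continuous test function $\Psi$, and average over $g_k$.

\medskip

{\it The number of solutions as a trace.} By parts (3) and (4) of Lemma \ref{L:geom}, for large $k$ the lattice $\tau^kD$ has a measurable fundamental domain $\mathscr{F}_k$ on which $H \ll Q^{k/2}$, and which contains any given compact set once $k$ is large enough. Regard $W_k$ as a function on $D$ that vanishes outside $\Gamma$. Let $K_k^\gamma$ be the operator on $L^2(\nu_k)$ whose kernel at $(x , y) \in \Gamma^2$ is
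\begin{equation}\label{E:kernel}
Q^{nk}\, W_k((x - y\gamma)d^{-1}) = \int_{\mathscr{F}_k} \overline{F_k(d\xi)}\; e(\xi\tau^{-k}(x - y\gamma))\, d\xi.
\end{equation}
The trace of the alternating product of $p$ factors,
$$
N_k = \mathrm{tr} \left( K_k^\gamma (K_k^1)^* K_k^1 \cdots (K_k^1)^* \right),
$$
counts the desired solutions with nonnegative weights. We will show that $\liminf N_k > 0$.

Restrict the integral in (\ref{E:kernel}) to a shell $B_Y$. The bilinear form of the resulting operator is
$$
(f , f') \mapsto \int_{\mathscr{F}_k \cap B_Y} \overline{F_k(d\xi)}\, F_k^f(\xi)\, F_k^{f'}(-\gamma\xi)\, d\xi.
$$
Multiplication by $d$ or by $\gamma$ preserves $\tau^kD$ and the Haar measure, and changes heights by bounded factors. By Proposition \ref{P:sums}, the operator therefore has norm
$$
O\left( Y^{(11-n)/2 - 1/n + 2\varepsilon} \right) = O\left( Y^{-1/(2n)} \right).
$$
This is where we need $n \geqslant 11$. Its kernel is $O(Y^C)$, and hence so is its Hilbert--Schmidt norm. Fix an even $p \geqslant 4$ with $(p - 2)/(2n) \geqslant 2C + 1$. The inequality $\Vert K \Vert_p^p \leqslant \Vert K \Vert^{p-2}\Vert K \Vert_2^2$ shows that the Schatten $p$-norm of our operator is $O(Y^{-1/p})$. If a bounded function of $\xi$ is inserted in the integral, this bound is multiplied by its supremum on $B_Y$.

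Let $\rho_r = \rho_r^\infty \otimes \rho_r^f$, $r \geqslant 1$, be the approximate identity on $D_\A$ made of the Fej\'er kernels on $M_n(\R)$ and the uniform densities on $r!\,\widehat{\cO}$. Its Fourier transform $\widehat{\rho}_r$ has compact support, is bounded by $1$, and tends to $1$ locally uniformly. Define $K_{k , r}^\gamma$ by inserting $\widehat{\rho}_r(\xi)$ in (\ref{E:kernel}). Summing over $Y = 1, 2, 4, \ldots$ gives
\begin{equation}\label{E:Schatten}
\sup_k \Vert K_k^\gamma \Vert_p < \infty \ \ \ \text{and} \ \ \ \lim_{r \to \infty} \sup_k \Vert K_k^\gamma - K_{k , r}^\gamma \Vert_p = 0.
\end{equation}
For fixed $r$ and large $k$, the trace formed from the operators $K_{k , r}$ equals
$$
\int \prod_{j = 1}^p \rho_r(L_j(x) - z_jd)\; d\nu_k^{\otimes p}(x)\, d\nu_k^{\otimes p}(z).
$$
As $k \to \infty$ this tends to the same integral for $\nu$, which is the product $I_r^\infty(\gamma)I_r^f(\gamma)$ of a real and a finite factor. By (\ref{E:Schatten}) and H\"older's inequality for traces,
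\begin{equation}\label{E:liminf}
\liminf_k N_k \geqslant \liminf_r I_r^\infty(\gamma) I_r^f(\gamma).
\end{equation}
Note that $I_r^f(u)$ makes sense for every $u \in U$, and does not depend on $\varphi$.

\medskip

{\it The real factor.} We claim that for every $\gamma$ one can choose $\varphi$ so that $\liminf I_r^\infty(\gamma) > 0$.

Given distinct $y , y' \in \mathscr{V}$, there is $x$ such that $x$, $x - y$ and $x - y'$ lie in $\mathscr{V}$ and have linearly independent kernels. Indeed, take generic vectors $v_0 , v_1 , v_2$ and put $xv_0 = 0$, $xv_1 = yv_1$, $xv_2 = y'v_2$. Each of the three matrices then has rank $2$ on the span of the $v_i$, and we define $x$ generically on a complement. Choose $x_2, x_4, \ldots , x_p \in \mathscr{V}$ distinct and with $x_p \neq x_2\gamma$. Apply the above to find each $x_i$ with $i$ odd. Then all $L_j$ lie in $\mathscr{V}$, and for odd $i$ the kernels of $x_i$, $L_{i-1}$, $L_i$ are independent (here $L_0 = L_p$). Put $z_j = L_jd^{-1}$.

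The map $\mathscr{V}^{2p} \to M_n(\R)^p$, $(x , z) \mapsto (L_j(x) - z_jd)_j$, vanishes at this point, and it is a submersion there. To see this, recall that the annihilator of the tangent space of $\mathscr{V}$ at $y$, for the trace form, is spanned by the adjugate $\mathrm{adj}\: y$, whose image is $\ker y$. If $(M_j)$ annihilates the image of the differential, then $M_j \in \R\, \mathrm{adj}\: L_j$ for all $j$, and $M_{i-1} + M_i \in \R\, \mathrm{adj}\: x_i$ for odd $i$. Hence all $M_j$ are zero.

If $\varphi$ is positive on a large enough compact set, then $\nu_\infty$ dominates a smooth positive measure on $\mathscr{V}$ near each of our $2p$ points. The image of $\nu_\infty^{\otimes 2p}$ then dominates a multiple of the Lebesgue measure near $0$, and the claim follows.

\medskip

{\it The finite factor.} Letting $k \to \infty$, we see that both bounds of Proposition \ref{P:sums} hold for $\nu$ on every shell $B_Y$. (For the second, take $f$ continuous first and then use density in $L^2(\nu)$.) In particular $\vert \widehat{\nu}(\xi) \vert^2 \overline{\widehat{\nu}(d\xi)}$ is integrable on $D_\A$. This function is a product of local factors, and for almost all $\ell$ the factor at $\ell$ equals $1$ on $\cO_\ell$, a set of volume $1$. So the integrals $\mathfrak{s}_\ell$ of these factors satisfy $\sum \vert \mathfrak{s}_\ell - 1 \vert < \infty$.

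By Fourier inversion, $\mathfrak{s}_\ell$ is the value at $0$ of the continuous density of $x - y - zd$, where $x , y , z$ are independent and uniform in $U_\ell$. As $d$ is admissible, this map vanishes at a point $(1 , c , z)$ with $c$ noncentral. It is a submersion there, because the tangent hyperplanes of $G$ at $1$ and at $c$ are different. Hence each $\mathfrak{s}_\ell$ is positive, and so is their product. Now $I_r^f(1)$ is the $p$-th power of the Schatten norm of an operator on $L^2(\nu_f)$, and the matrix coefficient of this operator at the constant function tends to $\prod \mathfrak{s}_\ell$. Thus $\liminf I_r^f(1) > 0$.

To pass from $1$ to nearby points, choose $\varphi$ adapted to $\gamma = 1$. Let $K_r$ be the operator on $L^2(\nu)$ with kernel $\int \rho_r(x - y - zd)\, d\nu(z)$. The argument that gave (\ref{E:Schatten}) shows that $K_r$ converges in the Schatten $p$-norm to an operator $K$. For $u \in U$, let $R_u$ be the unitary operator $f(y) \mapsto f(yu^{-1})$, with $u$ acting on the finite coordinate. Then
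$$
I_r^\infty(1)I_r^f(u) = \mathrm{tr}(K_rR_uK_r^*K_r \cdots K_r^*) \longrightarrow \mathrm{tr}(KR_uK^*K \cdots K^*) =: \Theta(u).
$$
The function $\Theta$ is continuous and $\Theta(1) > 0$, so $\Theta > 0$ on an open subgroup $U_0$. Since $I_r^f(u)/I_r^f(1) \to \Theta(u)/\Theta(1)$, we get $\liminf I_r^f(u) > 0$ for all $u \in U_0$. This conclusion does not involve $\varphi$.

Finally, given $\gamma \in \Gamma \cap U_0$, choose $\varphi$ adapted to $\gamma$. Then (\ref{E:liminf}) shows that $N_k > 0$ for large $k$.
\end{proof}

\begin{lemma}\label{L:admissible}
If $y \in D^\times$ and $\Trd y = 0$, then $ry$ is admissible for some integer $r \neq 0$.
\end{lemma}
\begin{proof}
Let $\ell \in \Sigma$. The polynomial function $(z , r) \mapsto (\Nrd(1 - rzy) - 1)/r$ on $G(\Q_\ell) \times \Q_\ell$ equals $-\Trd(zy)$ at $r = 0$. It vanishes at $(1 , 0)$, and its derivative in $z$ is nonzero there because $y$ is noncentral. So for every small $r \neq 0$ it has a zero $z$ close to $1$, and then $1 - rzy$ is a noncentral element of $U_\ell$. Choose $r$ small at all $\ell \in \Sigma$ and such that $d = ry \in \cO$.

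Let $\ell \notin \Sigma$. The condition at $\ell$ depends only on the double coset $U_\ell d U_\ell$, so we may assume that $d = \diag(d_1, \ldots , d_n)$. Take the matrix of an $n$-cycle, with a sign that makes its determinant $1$, and form $z$ by placing $u \in \Z_\ell$ in position $(1 , 1)$. Then $\det z = 1$, the matrix $zd$ is noncentral, and
$$
\det(1 - zd) = 1 - ud_1 + (-1)^nd_1 \cdots d_n.
$$
This equals $1$ for $u = (-1)^nd_2 \cdots d_n$.
\end{proof}

{\it Proof of Theorem 2.} Let $d$ be admissible and $c \in Z(d)$, say $1 - c = xd$. Then $xd$ commutes with $c$, so $dcd^{-1} = x^{-1}cx$. Thus conjugation by $d$ multiplies $c^{\pm 1}$ by one commutator of $\Gamma$. By Proposition \ref{P:paths}, $d\gamma d^{-1}\gamma^{-1}$ is a product of $p$ commutators for all $\gamma$ in some congruence subgroup. By Lemma \ref{L:admissible}, the same holds with $d$ replaced by any nonzero element of trace zero.

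Given $t$, choose a nonzero $y \in D$ with $\Trd y = \Trd(ty) = 0$. For $\gamma$ in a small enough congruence subgroup, put $\gamma' = y^{-1}\gamma y$. Then
$$
t\gamma t^{-1}\gamma^{-1} = \left( (ty)\gamma'(ty)^{-1}\gamma'^{-1} \right) \left( y\gamma'y^{-1}\gamma'^{-1} \right)^{-1}
$$
is a product of $2p$ commutators. \hfill $\Box$

\section{Proof of Theorem 1}\label{S:One}

Fix a nonprincipal ultrafilter on $\mathbb{N}$, and write $\st{X}$ for the ultrapower of $X$. By \L o\'s's theorem, the results of \S\ref{S:Tori}, Theorem 2, the Chinese Remainder Theorem and Dirichlet's theorem on primes all have counterparts for ultrapowers. We use them freely; primes may now be nonstandard, and all sets of primes are internal. Products of commutators, on the other hand, always have ordinary finite length. Let
$$
\chi \colon \st{\Gamma} \longrightarrow A := \st{\Gamma}/[\st{\Gamma} , \st{\Gamma}]
$$
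be the abelianization map.

\begin{prop}\label{P:finite}
The group $A$ is finite.
\end{prop}

We will prove this by embedding $A$ in a central extension, which we now describe.

\medskip

\noindent {\bf The central extension.} Let $J = \{ g \in D_f^\times \ \vert \ \Nrd g \in \Q^\times \}$. It contains $U$ as an open subgroup and $D^\times$ as a dense subgroup. Give $\st{J}$ the group topology defined by the principal congruence subgroups of $\st{U}$, of all nonzero levels in $\st{\Z}$. Then $\st{D}^\times$ is dense in $\st{J}$. Since $p$ in Theorem 2 does not depend on $t$, for each $t \in \st{D}^\times$ we have
\begin{equation}\label{E:germ}
\chi(tct^{-1}) = \chi(c) \ \ \text{for all} \ c \in \st{\Gamma} \ \text{sufficiently close to} \ 1.
\end{equation}
The same neighborhood of $1$ serves for all elements of the coset $\st{\Gamma}t$.

Let $E$ be the set of pairs $(g , \phi)$, where $g \in \st{J}$ and $\phi$ is the germ at $g$ of a function $\st{D}^\times \to A$ such that $\phi(x') = \phi(x)\chi(x^{-1}x')$ for $x , x'$ near $g$. The germs at a given $g$ form a torsor under $A$. Define the product of $(g , \phi)$ and $(g' , \phi')$ to be the germ $xy \mapsto \phi(x)\phi'(y)$ at $gg'$, where $x$ is near $g$ and $y$ is near $g'$. By (\ref{E:germ}), this germ is well defined and of the required kind. We obtain a central extension
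$$
1 \to A \longrightarrow E \longrightarrow \st{J} \to 1.
$$
It has a homomorphic section $s$ over $\st{D}^\times$, which takes $x$ to the germ with value $1$ at $x$. It also has a homomorphic section $\sigma$ over $\st{U}$, given by the germs of $\chi$. They are related by
\begin{equation}\label{E:sections}
\sigma(c) = s(c)\chi(c) \ \ \text{for} \ c \in \st{\Gamma}.
\end{equation}
Every element of $E$ lies in $s(\st{D}^\times)\sigma(\st{U})A$. So, by (\ref{E:germ}), a lift of $g \in \st{J}$ conjugates $\sigma(u)$ to $\sigma(gug^{-1})$ for all $u$ close enough to $1$.

For commuting $g , h \in \st{J}$, let $\langle g , h \rangle \in A$ be the commutator of their lifts. It is multiplicative in $h$ on the centralizer of $g$, and vice versa. By the preceding paragraph it is locally constant on the set of commuting pairs, and
\begin{equation}\label{E:recip}
\langle x , y \rangle = 1 \ \ \text{for commuting} \ x , y \in \st{D}^\times.
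\end{equation}

\medskip

\noindent {\bf Steinberg symbols.} Let $R$ be the ultrapower of the ring of finite adeles away from $\cA$. Let $R_0$ be its direct factor corresponding to the primes outside $\Sigma$, and let $\mathfrak{o} \subset R_0$ be the ultrapower of $\prod_{\ell \notin \Sigma} \Z_\ell$. Gaussian elimination takes a bounded number of steps. Hence $\SL_n(R)$, its factors corresponding to sets of primes, and $\cK = \SL_n(\mathfrak{o})$ are generated by elementary matrices, and are perfect. It follows that the inverse image in $E$ of one of these groups commutes with the lifts of its centralizer.

We use two facts about the Steinberg group $\mathrm{St}_n(R)$, in the notation of \cite{Milnor}. First, for $n \geqslant 5$ all its central extensions split \cite[\S5]{Milnor}. So it maps to $E$, and its image $E_1$ is the commutator subgroup of the inverse image of $\SL_n(R)$. In particular $E_1$ is perfect and normal in $E$. Second, suppose that for any finitely many unimodular pairs $(a_i , b_i)$ in a commutative ring there is $r$ such that all $a_i + b_ir$ are units. Then the kernel of $\mathrm{St}_n \to \SL_n$ over this ring is generated by Steinberg symbols \cite{vdK}. The ring of adeles has this property, and hence so does $R$. Thus $E_1 \cap A$ is generated by the elements
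$$
\{ x , y \} = \langle \diag(x, x^{-1}, 1, \ldots , 1) \, , \, \diag(y, 1, y^{-1}, 1, \ldots , 1) \rangle, \ \ \ x , y \in R^\times.
$$
Since $\sigma$ is a homomorphism, $\{ x , y \} = 1$ for $x , y \in \mathfrak{o}^\times$. Also, $\sigma$ takes an elementary matrix $e_{ij}(r)$ with $r \in \mathfrak{o}$ to the Steinberg generator $x_{ij}(r)$, because both are the commutator of lifts of $e_{ik}(r)$ and $e_{kj}(1)$.

A diagonal matrix $\delta$ acts on $\mathrm{St}_n(R)$ by $x_{ij}(r) \mapsto x_{ij}(\delta_ir\delta_j^{-1})$. This action multiplies $h_{ij}(u)$ by $\{ \delta_i/\delta_j , u \}$ and fixes the symbols \cite[\S9]{Milnor}. Therefore conjugation by any $g \in \GL_n(R)$ lifts to an automorphism of $E_1$ that is trivial on $E_1 \cap A$. The lift is unique because $E_1$ is perfect; so if $g$ is the component of an element of $\st{J}$, the lift is conjugation in $E$. For $g \in \GL_n(R_0)$, define a homomorphism
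$$
\theta_g \colon \cK \cap g^{-1}\cK g \to A \ \ \ \text{by} \ \ \ g \cdot \sigma(k) = \theta_g(k)\, \sigma(gkg^{-1}).
$$
Let $M \subset A$ be the subgroup generated by the $\{ x , u \}$ with $x \in R_0^\times$ and $u \in \mathfrak{o}^\times$.

\begin{lemma}\label{L:theta}
{\rm (1)} If $g \in \GL_n(\mathfrak{o})$, then $\theta_g$ is trivial. If $g$ is diagonal, then $\theta_g$ is trivial on the elementary matrices in its domain, and $\theta_g(\diag(u, u^{-1}, 1, \ldots , 1)) = \{ g_1/g_2 , u \}$.

{\rm (2)} Every $\theta_g$ takes values in $M$.

{\rm (3)} If $a \in \mathfrak{o} \cap R_0^\times$, $u \in \mathfrak{o}^\times$ and $u \equiv 1 \ (\mathrm{mod}\: a)$, then $\{ a , u \} = 1$.
\end{lemma}
\begin{proof}
Part (1) follows from the perfectness of $\cK$ and the above formulas. By (1) and the Cartan decomposition, it suffices to prove (2) for diagonal $g$. Over $\Z_\ell$, a matrix in the domain of $\theta_g$ is block triangular modulo $\ell$, the blocks being given by the valuations of the $g_i$. So Gaussian elimination can be carried out inside this domain, with pivots taken within the blocks, in a bounded number of steps. Hence the domain is generated by the elementary and diagonal matrices that it contains, which gives (2). For (3), write $u = 1 + ra$ and apply $\theta_g$, with $g = \diag(a, 1, \ldots , 1)$, to the identity
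$$
\diag(u, u^{-1}, 1, \ldots , 1) = e_{21}(-a/u)\, e_{12}(r)\, e_{21}(a)\, e_{12}(-r/u). \qedhere
$$
\end{proof}

\begin{lemma}\label{L:generic}
We have $E_1 \cap A = M$.
\end{lemma}
\begin{proof}
Write a symbol as $\langle g , h \rangle$, with $g , h \in \SL_n(R)$ diagonal. Choose a congruence subgroup $V$ of $\st{U}$ such that all commuting pairs in $gV \times hV$ have the same commutator. Let $S \supset \Sigma$ be a hyperfinite set of primes that contains the divisors of the level of $V$, and outside which $g$ and $h$ are integral. Proposition \ref{P:pairs} gives commuting $\gamma , \delta \in G(\st{\Q})$ whose $S$-components $\gamma_S$ and $\delta_S$ lie in $gV$ and $hV$. It also divides the remaining primes into two sets, such that the corresponding components $\gamma_1 , \gamma_2$ of $\gamma$ and $\delta_1 , \delta_2$ of $\delta$ satisfy $\delta_1 \in \cK$ and $\gamma_2 \in \cK$. By (\ref{E:recip}),
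$$
1 = \langle \gamma_S , \delta_S \rangle \langle \gamma_1 , \delta_1 \rangle \langle \gamma_2 , \delta_2 \rangle = \langle g , h \rangle \, \theta_{\gamma_1}(\delta_1)\, \theta_{\delta_2}(\gamma_2)^{-1}.
$$
Hence $\langle g , h \rangle \in M$, by Lemma \ref{L:theta}(2).
\end{proof}

\begin{lemma}\label{L:Mennicke}
The group $M$ is finite.
\end{lemma}
\begin{proof}
For coprime $a , b \in \st{\Z}$ with $a$ prime to $m$, put $(b/a) = \{ a , u \}$. Here $a$ is viewed in $R_0$, and $u \in \mathfrak{o}^\times$ is congruent to $b$ modulo $a$. By Lemma \ref{L:theta}(3) this is well defined. It is multiplicative in $a$ and in $b$, and depends on $b$ only modulo $a$. Let $m_1$ and $f_0$ be as in Lemma \ref{L:units}.

\medskip

\noindent {\bf Claim.} {\it If $b$ is a nonzero multiple of $m_1$, then $(b/a)$ depends on $a$ only modulo $m_1b$.}

\medskip

The integer $f_0(b)$ is prime to $m_1b$. By multiplicativity, it is enough to show that $(b/a) = 1$ for every $a$ of the form $f_0(b) + m_1br$. Put
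$$
f(X) = f_0(X) + m_1X\left( r + r'(X - b) \right).
$$
Then $f(b) = a$. As $m_1b$ is prime to $a$, we can choose $r'$ so that $f'(b) \equiv 1 \ (\mathrm{mod}\: a)$. By Lemma \ref{L:units}, $f$ is the characteristic polynomial of some $c \in \st{\Gamma} \cap \st{U}'$. The element $t = b - c$ commutes with $c$ and has norm $a$. Let $c_0$ and $t_0$ be the components of $c$ and $t$ outside $\Sigma$. By (\ref{E:recip}),
$$
\langle t , c_\Sigma \rangle \, \theta_{t_0}(c_0) = 1.
$$
Since $t$ is a unit at $\Sigma$, it normalizes $\st{U}_\Sigma$. Two sections over this group agree on its commutator subgroup, which contains $c_\Sigma$. So the first factor is trivial.

At a prime dividing $a$, the number $b$ is a simple root of the reduction of $f$. By Hensel's Lemma, $c_0$ is there integrally conjugate to a block matrix $\diag(u , c_1)$, where $b - u$ is $a$ times a unit and $b - c_1$ is integrally invertible. At the other primes $t_0$ is integrally invertible, and there we put $u = 1$. Let $a'$ be $a$ at the primes dividing $a$ and $1$ elsewhere, and let $g = \diag(a', 1, \ldots , 1)$. After conjugating by an element of $\GL_n(\mathfrak{o})$, we have $t_0 = gk$, with $k \in \GL_n(\mathfrak{o})$ commuting with $c_0$. Moreover, $c_0$ is the product of $\diag(u, u^{-1}, 1, \ldots , 1)$ and of elementary matrices that commute with $g$. By Lemma \ref{L:theta}(1),
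$$
1 = \theta_{t_0}(c_0) = \theta_g(c_0) = \{ a' , u \} = (b/a),
$$
which proves the claim.

\medskip

Every element of $R_0^\times$ is a unit of $\mathfrak{o}$ times a quotient of integers prime to $m$, so the symbols $(b/a)$ generate $M$. If $a'$ is prime to $am$, and $b'$ is congruent to $b$ modulo $a$ and to $1$ modulo $a'$, then $(b'/aa') = (b/a)$. Hence $M$ is already generated by the symbols with $a \equiv 1 \ (\mathrm{mod}\: m_1^2)$ and $b \equiv 0 \ (\mathrm{mod}\: m_1)$.

If $m_1$ divides $b$, then $(a + rb)^{m_1} \equiv a^{m_1} \ (\mathrm{mod}\: m_1b)$. So, on coprime pairs $(a , b) \equiv (1 , 0) \ (\mathrm{mod}\: m_1)$, the function $(b/a)^{m_1}$ depends on $a$ only modulo $b$, depends on $b$ only modulo $a$, and is multiplicative. That is, it is a Mennicke symbol for the ideal $m_1\st{\Z}$. By the theorem of Carter, Keller and Paige \cite[\S3]{Morris}, the universal Mennicke group of an ideal in a ring elementarily equivalent to $\Z$ is finite. Therefore $M$ has a finite exponent $N$.

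Take finitely many of the above generators $(b_i/a_i)$. By Dirichlet's theorem we may assume that the $b_i/m_1$ are distinct primes outside $\Sigma$. By the same theorem, there is then a prime $a$ with $a \equiv a_i \ (\mathrm{mod}\: m_1b_i)$ for all $i$. By the claim, all our generators lie in the image of the homomorphism $b \mapsto (b/a)$. It factors through the quotient of $(\st{\Z}/a\st{\Z})^\times$ by its $N$-th powers, which has at most $N$ elements. So every finitely generated subgroup of $M$ has order at most $N$, and hence so does $M$.
\end{proof}

The last ingredient is Wang's theorem for the algebra $\st{D}$. The argument is that of Yanchevskii \cite{Yan}.

\begin{lemma}\label{L:Wang}
We have $G(\st{\Q}) = [\st{D}^\times , \st{D}^\times]$.
\end{lemma}
\begin{proof}
A finite extension of $\st{\Q}$ is an ultraproduct of number fields. Since $D$ splits over $\R$, the Hasse--Schilling theorem shows that the reduced norm of $\st{D}$ is surjective over every such extension. We prove by induction on the index that $SK_1(B) = 1$ for every central simple algebra $B$, over a field $F$ of characteristic zero, with this surjectivity property. Both the property and $SK_1$ depend only on the Brauer class, so let $B \neq F$ be a division algebra. Recall that $SK_1(B)$ is killed by the index, and that its $q$-primary part injects under extensions of degree prime to $q$.

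Let $x \in B$ have norm $1$, and let $L$ be a maximal subfield containing $x$. Fix a prime $q$, and extend scalars to the fixed field of a Sylow $q$-subgroup of the Galois group of the normal closure of $L$. If the index drops, we are done by induction. Otherwise we may assume that $L$ contains a cyclic extension $F'/F$ of degree $q$. Let $B'$ be the centralizer of $F'$, and let $g \in B^\times$ induce a generator of $\mathrm{Gal}(F'/F)$. By Hilbert's Theorem 90 and surjectivity, there is $y \in B'^\times$ such that $gyg^{-1}y^{-1}$ has the same reduced norm in $B'$ as $x$. Now apply the induction hypothesis to $B'$.
\end{proof}

{\it Proof of Proposition \ref{P:finite}.} The group $\st{U}_\cA$ is normal in $\st{J}$, and $\sigma(\st{U}'_\cA)$ is the commutator subgroup of its inverse image. So $E_2 = E_1\sigma(\st{U}'_\cA)$ is normal in $E$. It contains $\sigma(\st{U}')$, and $E_2 \cap A = M$ by Lemma \ref{L:generic}. Thus $\overline{E} = E/E_2$ is a central extension, with kernel $A/M$, of the group
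$$
\overline{J} = \{ h \in \st{D}_\cA^\times \ \vert \ \Nrd h \in \st{\Q}^\times \} \, / \, \st{U}'_\cA.
$$
The scalars $z \in \st{\Q}_\cA^\times$ with $z^n \in \st{\Q}^\times$ give a subgroup of finite index in $\overline{J}$, because $\Q_\cA^\times/\Q_\cA^{\times n}$ and $G(\Q_\cA)/U'_\cA$ are finite. Given such a $z$ and any $h \in \overline{J}$, take $\lambda , x , y$ as in Lemma \ref{L:ramified}. Then $s(\lambda^{-1}x)$ and $s(y)$ give commuting lifts of $z$ and $h$. So the center of $\overline{E}$ has finite index, and $[\overline{E} , \overline{E}]$ is finite by Schur's theorem.

By Lemma \ref{L:Wang}, the image of $s(\st{\Gamma})$ in $\overline{E}$ is therefore finite. For $c \in \st{\Gamma} \cap \st{U}'$, formula (\ref{E:sections}) shows that the image of $s(c)$ is the class of $\chi(c)^{-1}$ in $A/M$. Since $\st{\Gamma} \cap \st{U}'$ has finite index in $\st{\Gamma}$, the group $A/M$ is finite. By Lemma \ref{L:Mennicke}, so is $A$. \hfill $\Box$

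\medskip

{\it Proof of Theorem 1.} Let $\Lambda$ contain $\Gamma$ as a subgroup of finite index, and let $C_j$ be the set of products of $j$ commutators of $\Lambda$. By Proposition \ref{P:finite}, there is a finite set $F \subset \st{\Lambda}$ such that $\st{\Lambda}$ is the union of the increasing sequence of internal sets $F \cdot \st{C_j}$, $j \in \mathbb{N}$. By countable saturation, $\st{\Lambda} = F \cdot \st{C_j}$ for one value of $j$. By \L o\'s's theorem, $\Lambda = F_0C_j$ for a finite set $F_0 \subset \Lambda$. Then $[\Lambda , \Lambda] = (F_0 \cap [\Lambda , \Lambda])\, C_j$, and so $\Lambda$ has finite commutator width. \hfill $\Box$

\medskip

\noindent {\bf Remark 5.6.} A nilpotent group with finite abelianization is finite. So the last argument shows that every word which defines a nilpotent variety of groups has finite width in $\Lambda$. Examples are $x^2$, $x^3$ and the iterated commutators $[x_1, \ldots , x_k]$.

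\end{document}
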